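\documentclass[11pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm,fullpage}
\usepackage[utf8]{inputenc}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\ball}{\mathcal{B}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\hdist}{\mathsf{hdist}}
\newcommand{\tr}{\operatorname{tr}}

\title{Exponential Lower Bounds on Approximate Semidefinite Lifts of Hyperbolicity Cones}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Generalized Lax Conjecture is now known to be false, but every hyperbolicity cone can still be approximated by semidefinite programs. We bound the size of such approximations from below. For some hyperbolic polynomial of degree $d$ in $n$ variables, Hausdorff error $d^{-5}$ requires matrices of dimension $\binom{n+d}{d}^{\Omega(1)}$, even if auxiliary variables are allowed. For $d\ge n^2$ this is optimal up to the constant in the exponent. The previous bound, $(n/d)^{\Omega(d)}$, required error $n^{-4nd}$ and allowed no auxiliary variables. For degree $n$ we obtain a bound of $2^{n^{\Omega(1)}}$ at error $1/3$. Finally, we give an explicit polynomial with a linear size circuit whose cone cannot be approximated within a constant factor by a spectrahedral cone of dimension $2^{o(n)}$.
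\end{abstract}

\section{Introduction}

A real form $p$ on $\R^n$ is \emph{hyperbolic} with respect to $e\in\R^n$ if $p(e)>0$ and $t\mapsto p(x+te)$ has only real roots for each $x\in\R^n$. By a theorem of G\aa rding \cite{Ga}, its \emph{hyperbolicity cone}
\[ K_p=\{x\in\R^n : p(x+te)\neq 0\text{ for all }t>0\} \]
is closed and convex. The barrier $-\log p$ makes these cones accessible to interior point methods \cite{Gu,Re}. Since the positive semidefinite cone is one of them, it is natural to ask how much of hyperbolic programming can be simulated by semidefinite programming.

There are two standard notions of simulation. A \emph{spectrahedral representation} of dimension $B$ describes a cone as $\{x: L(x)\succeq 0\}$, where $L$ is a linear map into the real symmetric $B\times B$ matrices. A \emph{semidefinite lift} of dimension $B$ describes it as
\[ \{x : L(x,u)\succeq 0\text{ for some }u\}, \]
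where $L$ is affine and $u$ is a vector of auxiliary variables. Work on the subject has centered on the following statement.

\begin{conjecture}[Generalized Lax Conjecture]
Each cone $K_p$ has a spectrahedral representation.
\end{conjecture}

The conjecture holds in three variables \cite{HV,LPR} and for the elementary symmetric polynomials $e_d$ \cite{Br}. The known representations for $e_d$ are exponentially large, whereas lifts of polynomial size exist \cite{SP}. Kummer and Netzer \cite{KN} recently reported a proof for all strictly hyperbolic polynomials. The general case was then refuted by OpenAI \cite{OA1}, who also constructed a hyperbolicity cone with no semidefinite lift \cite{OA2}.

These counterexamples concern exact representations. At finite accuracy a representation always exists, and the question is its size. Let $\ball$ be the Euclidean unit ball, and let $\hdist(K,K')$ be the Hausdorff distance between $K\cap\ball$ and $K'\cap\ball$. An \emph{$\eta$-approximate} representation or lift of $K$ is a representation or lift of a cone $K'$ with $\hdist(K,K')\le\eta$. Every closed convex cone has a diagonal $\eta$-approximate representation of dimension $(3/\eta)^n$, obtained from an $\eta$-net of the unit vectors in its dual cone.

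In the other direction, Raghavendra, Ryder, Srivastava and Weitz \cite{RRSW} showed that some hyperbolicity cones of degree $d$ require $\eta$-approximate spectrahedral representations of dimension $(n/d)^{\Omega(d)}$ when $\eta=n^{-4nd}$. Oliveira \cite{Ol} proved a conditional superpolynomial bound for exact representations of explicit cones. These results leave open the possibility that small semidefinite programs capture every hyperbolicity cone to inverse polynomial accuracy. Our main theorem rules this out.

\begin{theorem}[Main Theorem]\label{thm:main}
There is an absolute constant $\kappa>0$ such that the following hold whenever $n$ and $d$ are large enough.
\begin{enumerate}
\item[(i)] Some hyperbolic polynomial of degree $d$ in $n$ variables has a cone with no $d^{-5}$-approximate semidefinite lift of dimension at most $\binom{n+d}{d}^{\kappa}$.
\item[(ii)] Some hyperbolic polynomial of degree $n$ in $n$ variables has a cone with no $\frac13$-approximate semidefinite lift of dimension at most $2^{n^\kappa}$.
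\end{enumerate}
\end{theorem}

Since $\binom{n+d}{d}\ge (n/d)^d$, part (i) contains the theorem of \cite{RRSW}. It replaces the exponentially small error by one that is polynomial in $d$ and independent of $n$, it allows auxiliary variables, and it covers $d>n$. For $d\ge n^2$ and $\eta=d^{-5}$, the bound is at least $\eta^{-\kappa n/10}$, which matches the upper bound $(3/\eta)^n$ up to the constant in the exponent. In this range, hyperbolicity cones are essentially as hard to approximate as arbitrary convex cones.

As in \cite{RRSW}, the polynomials above come from a counting argument and have exponentially many coefficients. For spectrahedral representations we can also give an explicit example. Let
\[ c(h,y)=\sum_{i=1}^3 h_i^2(y_i^2+y_{i+1}^2)-2\sum_{i<j}h_iy_ih_jy_j \qquad (h,y\in\R^3,\ y_4=y_1) \]
be the form of Choi and Lam \cite{CL}, which is nonnegative but not a sum of squares. Define
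\[ F(t,h,y)=\frac{2|y|^2}{t}+\frac{c(h,y)}{t(t^2-|h|^2)},\qquad
q_k=\Big(z-\sum_{i=1}^kF(t_i,h^i,y^i)\Big)\prod_{i=1}^k t_i(t_i^2-|h^i|^2). \]
Then $q_k$ is a form of degree $3k+1$ in $7k+1$ variables, with an arithmetic circuit of size $O(k)$. Let $e$ be the point with $z=k$, $t_i=1$ and $h^i=y^i=0$, and put $\ell=(z+\sum_i t_i)/2k$. For a cone $K$, let $K^\eta=\{x: x+\eta\,\ell(x)e\in K\}$. On the slice $\ell=1$, this is the dilation of $K$ about $e$ by the factor $1+\eta$.

\begin{theorem}[Explicit Cones]\label{thm:explicit}
The form $q_k$ is hyperbolic with respect to $e$. Let $K$ be its cone. There is an absolute constant $\kappa>0$ such that if $K\subseteq K'\subseteq K^{\kappa}$, or if $\hdist(K,K')\le\kappa/k$, then every spectrahedral representation of $K'$ has dimension at least $2^{\kappa k}$.
\end{theorem}

Two natural strengthenings remain open. We do not obtain a bound of $2^{\Omega(n)}$ at constant Hausdorff error, and we have no explicit example that is hard for lifts.

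\subsection{Proof Overview}

We follow the plan of \cite{RRSW}: construct a doubly exponential number of cones that are far apart, and show that small semidefinite programs are too few to approximate them all. There are four steps.

\begin{enumerate}
\item We perturb the product $e_{r+1}e_{r-1}$. Amini and Br\"and\'en \cite{AB} discovered, while constructing non-representable hyperbolic matroids, that it stays hyperbolic under a large family of perturbations. We observe that these perturbations decide, independently for each $r$-set $S$, whether the indicator vector $\one_S$ is on the boundary of the cone or at inverse polynomial depth inside it (Section \ref{sec:perturb}).

\item This gives many cones at inverse polynomial distance. For $d\gg n$ we restrict them to the slack vectors of a product of polygons (Section \ref{sec:poly}).

\item To reach constant distance, we let $S$ range over an expander code, hash the codewords into buckets, and impose the hyperbolic constraint separately in each bucket. A small semidefinite program certifies that distinct codewords rarely collide. Averaging over hash functions then turns a shallow cut into a deep one (Section \ref{sec:const}).

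\item We bound the number of well separated cones that have small lifts (Section \ref{sec:count}).
\end{enumerate}

Theorem \ref{thm:explicit} has a different proof (Section \ref{sec:explicit}). We show that the near-kernel vectors of an approximating pencil carry a constant amount of quantum information about each of the $k$ summands.

We use the following facts from \cite{Ga}. The cone $K_p$ is the closure of the component of $\{p\neq0\}$ containing $e$, and any interior point of $K_p$ may replace $e$. Hence, if the image of a linear map $\Lambda$ meets the interior of $K_p$, then $p\circ\Lambda$ is hyperbolic with cone $\Lambda^{-1}(K_p)$. A product of hyperbolic polynomials in disjoint variables has the product cone.

Distances between cones are unchanged if we add unused variables. We may also raise the degree without changing the cone, by multiplying by the linear form that sends $x$ to minus the sum of the roots of $p(x+te)$. A linear change of variables lets us work with any Euclidean norm. Finally, if $z\in K$ and the linear functional $\xi$ is nonnegative on $K'$, then
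\begin{equation}\label{eq:sep}
\hdist(K,K')\ge \frac{-\xi(z)}{\|\xi\|\,\|z\|}.
\end{equation}

\section{Large Hyperbolic Perturbations of $e_{r+1}e_{r-1}$}\label{sec:perturb}

Fix $1\le r<N$. For a family $\F$ of $r$-subsets of $[N]$, define
\[ P_\F(x)=e_{r+1}(x)\,e_{r-1}(x)+\frac1{r+1}\sum_{S\in\F}\ \prod_{i\in S}x_i^2 . \]
Up to the value of the constant $\frac1{r+1}$, the next theorem and the inequality behind it are due to Amini and Br\"and\'en \cite{AB}. We include a proof for completeness. Write $x^2=(x_1^2,\dots,x_N^2)$.

\begin{theorem}[Hyperbolicity of the Perturbations]\label{thm:hyp}
For every $\F$, the form $P_\F$ is hyperbolic with respect to $\one$, and its cone contains $\R^N_+$.
\end{theorem}

\begin{proof}
Consider more generally $P=e_{r+1}e_{r-1}+M/(r+1)$, where $M=\sum_{|S|=r}a_S\prod_{i\in S}x_i^2$ and $a_S\in[0,1]$. We have $P(\one)>0$. By continuity of roots, we may assume that all $a_S\in(0,1)$ and that $x$ has distinct coordinates. Every point $y$ of the line $x+t\one$ then has at most one zero coordinate, so $0<M(y)<e_r(y^2)$.

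The polynomial $e_r(x+t\one)$ is a positive multiple of the $(N-r)$th derivative of $\prod_i(t+x_i)$. So it has $r$ simple real roots, and these are separated by the $r-1$ roots of $e_{r-1}(x+t\one)$. At a root of $e_{r-1}$ we have $P=M/(r+1)>0$. At a root of $e_r$, Lemma \ref{lem:turan} below gives $P(y)\le (M(y)-e_r(y^2))/(r+1)<0$. Since $P(x+t\one)>0$ for large $|t|$, there are $2r$ sign changes, and all the roots are real. The last assertion holds because $P_\F$ has nonnegative coefficients.
\end{proof}

\begin{lemma}[Tur\'an Inequality with a Remainder]\label{lem:turan}
For all $r\ge0$ and all real vectors $x$,
\[ e_r(x)^2-e_{r+1}(x)e_{r-1}(x)\ge \frac{e_r(x^2)}{r+1}. \]
\end{lemma}

\begin{proof}
The case $r=0$ is an equality, as $e_{-1}=0$. Let a superscript $(i)$ indicate that $x_i$ is deleted. From $je_j=\sum_i x_ie_{j-1}^{(i)}$ and $e_j=e_j^{(i)}+x_ie_{j-1}^{(i)}$ we get
\[ re_r^2-(r+1)e_{r+1}e_{r-1}=\sum_i x_i\big(e_{r-1}^{(i)}e_r-e_r^{(i)}e_{r-1}\big)
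=\sum_i x_i^2\big((e_{r-1}^{(i)})^2-e_r^{(i)}e_{r-2}^{(i)}\big). \]
By induction, the right side is at least $\frac1r\sum_i x_i^2e_{r-1}^{(i)}(x^2)=e_r(x^2)$. Add $e_r^2$ to the left side and divide by $r+1$.
\end{proof}

The next lemma shows that the choice of $\F$ has a visible effect on the cone. For a set $S$, let $\xi_S(y)=\sum_{j\notin S}y_j$.

\begin{lemma}[Boundary or Deep Interior]\label{lem:dent}
Let $S$ be an $r$-subset of $[N]$.
\begin{enumerate}
\item[(a)] If $S\notin\F$, then $\xi_S\ge0$ on $K_{P_\F}$.
\item[(b)] Suppose $S\in\F$. If $x$ has support $S$ and $x_i\ge\mu>0$ for all $i\in S$, then $x-t\one\in K_{P_\F}$ for $t=\frac{\mu}{r(r+1)N}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $x\ge0$ have support $S$, and put $\pi=\prod_{i\in S}x_i$ and $\sigma=\sum_{i\in S}1/x_i$. Let $a=1$ if $S\in\F$ and $a=0$ otherwise. We have $e_{r-1}(x)=\pi\sigma$ and $e_{r+1}(x+sy)=s\pi\xi_S(y)+O(s^2)$. The monomials $\prod_{i\in T}x_i^2$ with $T\neq S$ vanish to second order at $x$. Therefore
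\[ \frac{P_\F(x+sy)}{\pi^2}=\frac{a}{r+1}+s\Big(\sigma\,\xi_S(y)+\frac{2a}{r+1}\sum_{i\in S}\frac{y_i}{x_i}\Big)+O(s^2). \]
Suppose $a=0$ and $y\in K_{P_\F}$. Then $x+sy\in K_{P_\F}$ for all $s>0$, so the left side is nonnegative. This proves (a).

If $a=1$, the roots $-\lambda_j$ of $P_\F(x+s\one)$ are negative. The logarithmic derivative at $s=0$ is
\[ \sum_j\frac1{\lambda_j}=\sigma\big((r+1)(N-r)+2\big)\le\frac{r(r+1)N}{\mu}. \]
So every $\lambda_j\ge t$, which proves (b).
\end{proof}

\section{Separation at Inverse Polynomial Distance}\label{sec:poly}

\begin{lemma}[First Packing]\label{lem:pack1}
For large $n$ and $d$, there are $2^m$ hyperbolic polynomials of degree $d$ in $n$ variables, with $m\ge\binom{n+d}{d}^{1/126}$, whose cones have pairwise distance at least $4d^{-5}$.
\end{lemma}

\begin{proof}
It is enough to use degree at most $d$ and at most $n$ variables.

\medskip\noindent\textbf{Case $d\le 10n$.} Take $N=n$ and $r=\lfloor\min(n,d)/2\rfloor\ge d/21$, and use all the polynomials $P_\F$. Thus $m=\binom nr$. Give $\R^n$ the Euclidean norm
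\[ \|x\|^2=|x|^2+\langle\one,x\rangle^2/r. \]
Let $S\in\F\setminus\F'$, and put $z=\one_S-t\one$ with $t=1/(r(r+1)n)$. By Lemma \ref{lem:dent}, we have $z\in K_{P_\F}$, while $\xi_S\ge0$ on $K_{P_{\F'}}$.

Since $|z|^2\le r$ and $0\le\langle\one,z\rangle\le r$, we have $\|z\|\le\sqrt{2r}$. Writing $\xi_S(x)=\langle\one,x\rangle-\langle\one_S,x\rangle$ shows that $\|\xi_S\|\le\sqrt{2r}$. By \eqref{eq:sep}, the distance between the two cones is at least
\[ \frac{t(n-r)}{2r}\ge\frac1{4r^2(r+1)}\ge d^{-3}. \]
Finally, $n/r\ge2$ gives $\binom{n+d}{d}\le(33n/d)^d\le(17n/r)^{d}\le(n/r)^{126r}\le m^{126}$.

\medskip\noindent\textbf{Case $d>10n$.} Put $k=\lfloor (n-1)/2\rfloor$ and $M=\lfloor d/2k\rfloor\ge10$. Take $N=kM\le d/2$ and $r=N-2k$. Let $u_1,\dots,u_M\in\R^2$ be equally spaced unit vectors. Define a linear map $\Lambda:\R\times(\R^2)^k\to\R^N$ by
\[ \Lambda(y)_{ij}=y_0-\langle y_i,u_j\rangle . \]
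It sends $e=(1,0,\dots,0)$ to $\one$, so each $P_\F\circ\Lambda$ is hyperbolic.

Let $y_0=1$, and let each $y_i$ be a vertex of the regular polygon $\{w:\langle w,u_j\rangle\le1\text{ for all }j\}$. Then $|y_i|\le2$, and $\Lambda(y)$ has exactly $2k$ zero coordinates. Its other coordinates are at least
\[ 1-\frac{\cos(3\pi/M)}{\cos(\pi/M)}=4\sin^2(\pi/M)\ge \frac{16}{M^2}. \]
The $m=M^k$ choices of $y$ give distinct supports of size $r$. Let $\F$ range over all families of these supports.

Suppose $S\in\F\setminus\F'$ is the support of $\Lambda(y)$. Lemma \ref{lem:dent} shows that $z=y-te$ lies in the cone of $P_\F\circ\Lambda$, for some $t\in[16/(M^2N^3),1]$. It also shows that $\xi=\xi_S\circ\Lambda$ is nonnegative on the cone of $P_{\F'}\circ\Lambda$. Here $\xi(z)=-2kt$, $|\xi|\le2k\sqrt2$ and $|z|\le\sqrt{5k}$. So the distance is at least $t/\sqrt{10k}\ge5N^{-5}\ge 4d^{-5}$. Finally, $\binom{n+d}{n}\le(3(M+2))^n\le M^{2n}\le m^6$.
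\end{proof}

\section{Separation at Constant Distance}\label{sec:const}

\begin{lemma}[Second Packing]\label{lem:pack2}
There is a constant $C$ such that, for all large $R$, there are $2^{2^R}-1$ hyperbolic polynomials of degree at most $R^C$, on a common Euclidean space of dimension at most $R^C$, whose cones have pairwise distance $1-O(1/R)$.
\end{lemma}

Let $\C\subseteq\Sigma^R$ be a code over an alphabet of constant size. For $x,v\in\C$, let $\tau(x,v)$ be the fraction of positions in which they differ. Call a kernel $g:\C\times\C\to\R$ \emph{cheap} if $g(x,v)=\tr(G(x)H(v))$ for positive semidefinite matrices $G(x),H(v)$ of dimension $R^{O(1)}$. This is a small positive semidefinite factorization in the sense of \cite{GPT}. All implied constants in this section are absolute.

Direct sums and tensor products show that cheapness is preserved by nonnegative combinations of $R^{O(1)}$ kernels and by products of $O(1)$ kernels. The square of a kernel of rank $R^{O(1)}$ is cheap. So is any nonnegative kernel that depends on only $O(1)$ positions of $x$ and $v$.

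\begin{lemma}[Certified Hashing]\label{lem:hash}
For all large $R$ there are a code $\C\subseteq\Sigma^R$ with $|\Sigma|=O(1)$ and $|\C|\ge2^R$, a set $I$ of size $R^{O(1)}$, and unit vectors $\phi(x)\in\R_+^I$ for $x\in\C$, such that $\tau\cdot(R^{-4}-\beta)$ is cheap, where $\beta(x,v)=\langle\phi(x),\phi(v)\rangle$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem:pack2}]
Apply Section \ref{sec:perturb} to the ground set $[R]\times\Sigma$, with $r=R$ and $N=R|\Sigma|$. We identify a codeword $x$ with the $R$-set $\{(u,x_u):u\in[R]\}$, so each $\F\subseteq\C$ defines a form $P_\F$. Put
\[ t=\frac1{R(R+1)N},\qquad \epsilon=t(N-R)\ge\frac1{2R(R+1)},\qquad \sigma=\frac{R^{-3}}{\epsilon}\le\frac4R,\qquad \zeta_x=\one_x-t\one . \]
Then $\xi_v(\zeta_x)=R\tau(x,v)-\epsilon$. The kernel $\frac R\epsilon\,\tau\,(R^{-4}-\beta)+\sigma(1-\tau)$ is cheap, say equal to $\tr(G(x)H(v))$. Expanding the right side verifies that, for all $x,v\in\C$,
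\begin{equation}\label{eq:kernel}
\sigma-\beta(x,v)=\epsilon^{-1}\beta(x,v)\,\xi_v(\zeta_x)+\tr(G(x)H(v)).
\end{equation}

Let $V$ be the linear span of the vectors
\[ \Psi(x)=\big(1,\ \phi(x),\ (\phi_i(x)\zeta_x)_{i\in I},\ G(x)\big),\qquad x\in\C, \]
and write its points as $(y_0,y,(Z_i)_{i\in I},Y)$. By \eqref{eq:kernel} and linearity, the identity
\begin{equation}\label{eq:linear}
\sigma y_0-\langle y,\phi(v)\rangle=\epsilon^{-1}\sum_{i\in I}\phi_i(v)\,\xi_v(Z_i)+\tr(YH(v))
\end{equation}
holds on $V$ for every $v\in\C$. For each nonempty $\F\subseteq\C$ and a small $\delta>0$, define on $V$ the form
\[ p_\F=y_0\cdot\det(Y+\delta y_0\mathrm{Id})\cdot\prod_{i\in I}P_\F(Z_i+\delta y_0\one). \]
Its degree and the dimension of $V$ are both $R^{O(1)}$.

Let $x\in\F$. By Lemma \ref{lem:dent}(b), at the point $\Psi(x)$ the argument of each factor lies in the interior of that factor's cone. Hence $p_\F$ is hyperbolic, its cone $K_\F$ is defined by the conditions
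\[ y_0\ge0,\qquad Y+\delta y_0\mathrm{Id}\succeq0,\qquad Z_i+\delta y_0\one\in K_{P_\F}\quad(i\in I), \]
and $\Psi(x)\in K_\F$.

Now let $v\in\C\setminus\F$. On $K_\F$, Lemma \ref{lem:dent}(a) gives $\xi_v(Z_i)\ge-\delta y_0N$, and we also have $\tr(YH(v))\ge-\delta y_0\tr H(v)$. Choose $\delta$, independently of $\F$ and $v$, so small that the right side of \eqref{eq:linear} is at least $-\sigma y_0$. Then
\[ \chi_v:=2\sigma y_0-\langle y,\phi(v)\rangle\ge0\quad\text{on }K_\F,\qquad\text{whereas}\quad \chi_v(\Psi(v))=2\sigma-1 . \]

Give $V$ the Euclidean norm whose square is $\sigma y_0^2+|y|^2+\delta'(\sum_i|Z_i|^2+\|Y\|_F^2)$. Choose $\delta'>0$ so small that $\|\Psi(v)\|^2\le1+2\sigma$ for all $v$. We have $\|\chi_v\|^2\le1+4\sigma$. Applying \eqref{eq:sep} with a codeword $v\in\F'\setminus\F$ gives
\[ \hdist(K_\F,K_{\F'})\ge\frac{1-2\sigma}{\sqrt{(1+2\sigma)(1+4\sigma)}}=1-O(1/R).\qedhere \]
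\end{proof}

The norm gives little weight to $Z$ and $Y$, so the separation is already visible in the projections of the cones onto $(y_0,y)$.

It remains to prove Lemma \ref{lem:hash}. We write two classical arguments as identities among cheap kernels: the distance bound for expander codes \cite{SS}, and the hitting property of expander walks \cite{AKS}.

\begin{proof}[Proof of Lemma \ref{lem:hash}]
Put $\lambda=1/200$, and fix a large even constant $\Delta$. For all large $R$ there is a simple $\Delta$-regular graph on $[R]$ whose normalized adjacency matrix $A$ satisfies $\|A-J\|\le\lambda$, where $J$ is the averaging operator \cite{Fr}. The Gilbert--Varshamov bound gives a linear code $\Sigma\subseteq\mathbb F_2^\Delta$ of dimension at least $3\Delta/4$ and distance at least $2\lambda\Delta$. Order the edges at each vertex, so that a symbol of $\Sigma$ labels these edges with bits. Let $\C\subseteq\Sigma^R$ consist of the words in which each edge receives the same bit from both endpoints. Its dimension is at least $3\Delta R/4-\Delta R/2\ge R$.

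For functions on $[R]$, use the inner product $\langle f,g\rangle=\E_u f(u)g(u)$. Given $x,v\in\C$, let $a(u)$ indicate that $x_u=v_u$, and put $\bar a=1-a$. Thus $\tau=\E_u\bar a(u)$.

\medskip\noindent\textbf{The distance of the code.} If $\bar a(u)=1$, then $\bar a=1$ on at least $2\lambda\Delta$ neighbors of $u$. So the kernel $\bar a(u)\big((A\bar a)(u)-2\lambda\big)$ is nonnegative. It depends on $\Delta+1$ positions, and is therefore cheap. Since $J+\lambda\mathrm{Id}-A\succeq0$, the kernel $\langle\bar a,(J+\lambda\mathrm{Id}-A)\bar a\rangle$ is a sum of $R$ squares of kernels of rank $O(R)$. Hence
\begin{equation}\label{eq:distance}
\tau(\tau-\lambda)=\big(\langle\bar a,A\bar a\rangle-2\lambda\tau\big)+\langle\bar a,(J+\lambda\mathrm{Id}-A)\bar a\rangle
\end{equation}
is cheap.

\medskip\noindent\textbf{Walks.} Put $\theta=1-\lambda+\lambda^2<1$, and let $j=O(\log R)$ be the least integer with $\theta^j\le R^{-4}$. Define $f_0=a$ and $f_{i+1}=a\cdot Af_i$, where the product is pointwise. For $i\le j$, the kernel $f_i(u)$ is an average of $\Delta^i$ products of $i+1$ values of $a$. Its rank is thus at most $(\Delta|\Sigma|)^{i+1}=R^{O(1)}$. Using $f_i=a\cdot f_i$, we have
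\begin{align*}
(1-\tau+\lambda^2)\|f_i\|^2-\|f_{i+1}\|^2
={}&\|\bar a\cdot Af_i\|^2+\langle f_i,(J+\lambda^2\mathrm{Id}-A^2)f_i\rangle\\
&+\tfrac12\E_{u,u'}\big(f_i(u)a(u')-f_i(u')a(u)\big)^2 .
\end{align*}
As $J+\lambda^2\mathrm{Id}-A^2\succeq0$, the right side is a sum of $R^{O(1)}$ squares of kernels of rank $R^{O(1)}$. Multiply it by $\tau$, and add \eqref{eq:distance} multiplied by $\|f_i\|^2$. This shows that $\tau(\theta\|f_i\|^2-\|f_{i+1}\|^2)$ is cheap. Since $\|f_0\|^2=1-\tau$, so is
\[ \tau\big(R^{-4}-\|f_j\|^2\big)=(R^{-4}-\theta^j)\tau+\theta^j\tau^2+\sum_{i<j}\theta^{j-1-i}\,\tau\big(\theta\|f_i\|^2-\|f_{i+1}\|^2\big). \]

Finally, let $W$ be the set of walks with $2j$ steps. Then $\|f_j\|^2$ is the fraction of walks $w\in W$ along which $x$ and $v$ agree. Take $I=W\times\Sigma^{2j+1}$. Let $\phi(x)$ have the entry $|W|^{-1/2}$ in position $(w,x|_w)$ for each $w\in W$, and zeros elsewhere. Then $\beta=\|f_j\|^2$.
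\end{proof}

\section{Counting Semidefinite Lifts}\label{sec:count}

Counting arguments for semidefinite lifts go back to Bri\"et, Dadush and Pokutta \cite{BDP}. The proof below adapts to cones the normalization of Averkov, Kaibel and Weltge \cite{AKW}.

\begin{lemma}[Few Separated Lifts]\label{lem:count}
Let $0<\delta<1$ and $b=B+n+2$. Suppose that $X$ cones in $\R^n$ have lifts of dimension at most $B$ and pairwise distance at least $\delta$. Then $\log X=O(b^4\log(b/\delta))$.
\end{lemma}

\begin{proof}
Let $K$ be one of the cones, with lift $L(x,u)\succeq0$. We may assume that the coefficient matrices of $u$ are linearly independent, so that $u$ has at most $B^2$ coordinates. The set
\[ Q=\{(x,u):L(x,u)\succeq0,\ |x|\le1,\ \tr L(x,u)\le\rho\} \]
is compact and is defined by a matrix inequality of dimension at most $b$. For large $\rho$, its projection onto $x$ is within Hausdorff distance $\delta/4$ of $K\cap\ball$.

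Let $k=\dim Q\le b^2$. By John's theorem, there are affine coordinates $w\in\R^k$ on the affine hull of $Q$ in which $Q$ lies between the balls of radii $1$ and $k$ about the origin. Write the defining inequality as $A_0+A(w)\succeq0$, with $A$ linear. Since $A_0\pm A(w)\succeq0$ for $|w|\le1$, every $A(w)$ vanishes on $\ker A_0$. After deleting this kernel, applying a congruence and padding, we have
\[ Q=\{w:\mathrm{Id}_b+A(w)\succeq0\},\qquad \|A(w)\|\le|w| . \]
The projection onto $x$ has the form $w\mapsto x_0+Tw$. It maps the unit ball into $\ball$, so $|x_0|\le1$ and $\|T\|\le1$. Thus $(A,x_0,T)$ is a list of at most $3b^4$ numbers in $[-1,1]$.

Suppose two cones have the same $k$, and their lists differ by at most $\epsilon=\delta/(7b^6)$ in each entry. For $w\in Q$ we get $\|A(w)-A'(w)\|\le\epsilon b^4$, so $w'=w/(1+\epsilon b^4)$ lies in $Q'$. The projections of $w$ and $w'$ differ by at most
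\[ |x_0-x_0'|+|T(w-w')|+|(T-T')w'|\le3\epsilon b^6<\delta/2 . \]
By symmetry, the two cones are at distance less than $\delta$. Hence $X\le(b^2+1)\lceil2/\epsilon\rceil^{3b^4}$.
\end{proof}

\section{Proof of the Main Theorem}

\begin{proof}[Proof of Theorem \ref{thm:main}]
(i) Put $D=\binom{n+d}{d}$ and $\kappa=1/600$. For large $n$ and $d$ we have $n+d\le D^\kappa$. Suppose that each cone in Lemma \ref{lem:pack1} has a $d^{-5}$-approximate lift of dimension $B\le D^\kappa$. The approximating cones then have pairwise distance at least $2d^{-5}$. Lemma \ref{lem:count} gives
\[ D^{1/126}=O(D^{4\kappa}\log D), \]
which is false for large $D$.

(ii) Apply Lemma \ref{lem:pack2} with $R=\lfloor n^{1/C}\rfloor$, and pad the degree and the number of variables to $n$. Suppose that each of these cones has a $\frac13$-approximate lift of dimension at most $B$. For large $n$, the approximating cones have pairwise distance at least $1/4$. Lemma \ref{lem:count} gives $2^R=O(b^4\log b)$, so $B+n+2\ge2^{R/5}$ for large $n$. This proves the claim for every $\kappa<1/C$.
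\end{proof}

The same proof allows any constant below $1/2$ in place of $1/3$.

\section{An Explicit Family}\label{sec:explicit}

The function $F$ is a variant of the function $\tr(Q(y)X^{-1})$ used in \cite{OA2}, with $X$ an arrow matrix. The use of the Choi--Lam form to obstruct a pencil comes from \cite{OA1}. We need a version of this obstruction that is stable under errors and independent of the dimension of the pencil, so that it adds up over the $k$ summands.

\begin{lemma}[The Cone of $q_k$]\label{lem:cone}
The form $q_k$ is hyperbolic with respect to $e$. Its cone is the closure of
\[ U=\Big\{t_i>|h^i|\text{ for all }i,\quad z>\sum_iF(t_i,h^i,y^i)\Big\}. \]
\end{lemma}

\begin{proof}
As a quadratic form in $h$, the form $c(h,y)$ is positive semidefinite with trace $2|y|^2$. So $\gamma=c(h,y)/|h|^2$ lies in $[0,2|y|^2]$, where we set $\gamma=0$ if $h=0$. The numerators in
\begin{equation}\label{eq:fractions}
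F(t,h,y)=\frac{2|y|^2-\gamma}{t}+\frac{\gamma/2}{t-|h|}+\frac{\gamma/2}{t+|h|}
\end{equation}
are therefore nonnegative. At the point $x+se$ with $x$ real and $\operatorname{Im}s>0$, it follows that $z-\sum_iF$ has positive imaginary part. The other factors of $q_k$ are nonzero there. As $q_k(e)=k$, this proves hyperbolicity.

The set $U$ is open and connected, it contains $e$, and $q_k>0$ on it. Since $0<z-\sum_iF\le z$ on $U$, the form $q_k$ vanishes on the boundary of $U$. So $U$ is the component of $\{q_k\ne0\}$ containing $e$.
\end{proof}

In particular, $F$ is convex on $\{t>|h|\}$. Let $K_1\subset\R^8$ be the cone of $q_1$, and let $e_z$ be the unit vector in the $z$ direction. Let $\A$ be the countable set of boundary points $(F(1,h,y),1,h,y)$ with $h,y$ rational and $|h|<1$. A \emph{density matrix} is a positive semidefinite matrix of trace one.

\begin{lemma}[No Common State]\label{lem:rigid}
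There are $\epsilon>0$ and a finite set $\A_0\subset\A$ with the following property. Let $L$ be a linear pencil of any dimension that is positive semidefinite on $K_1$ and satisfies $L(e_z)=\mathrm{Id}$. Then all density matrices $\rho$ and $(\rho_\alpha)_{\alpha\in\A_0}$ satisfy
\[ \E_{\alpha\in\A_0}\Big[\tr(\rho_\alpha L(\alpha))+\|\rho_\alpha^{1/2}-\rho^{1/2}\|_F^2\Big]\ge2\epsilon . \]
\end{lemma}

We prove this in the appendix.

\begin{proof}[Proof of Theorem \ref{thm:explicit}]
Let $\iota_i:\R^8\to\R^{7k+1}$ place $(t,h,y)$ in the $i$th block and keep $z$. Then $\iota_i(K_1)\subseteq K$ and $\iota_i(e_z)=e_z$. For $a\in\A_0^k$, put $x(a)=\sum_i\iota_i(a_i)$.

\medskip\noindent\textbf{Multiplicative error.} Suppose $K\subseteq K'\subseteq K^\eta$, where $K'=\{L\succeq0\}$ has dimension $B$. Let $\xi_a$ be the linear functional obtained from $z-\sum_iF$ by linearizing at $x(a)$. By convexity and homogeneity, $\xi_a\ge0$ on $K$ and $\xi_a(x(a))=0$. Since $\A_0$ is finite, $\xi_a(e)=O(k)$ and $\ell(x(a))=O(1)$. So for $\eta$ below an absolute constant $\eta_0$, none of the points $x(a)-\epsilon ke_z$ lies in $K^\eta$. Hence $L$ is not positive semidefinite at any of them.

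Add to $L$ a tiny positive multiple of $z\,\mathrm{Id}$. This preserves the preceding property, as well as positivity on $K$. After a congruence we may thus assume $L(e_z)=\mathrm{Id}$. For each $a$ there is now a density matrix $\rho_a$ with
\[ \sum_i\tr\big(\rho_a\,L(\iota_i(a_i))\big)=\tr\big(\rho_aL(x(a))\big)<\epsilon k . \]
Choose $a$ uniformly, and put $\rho=\E\rho_a$ and $\rho_{i,\alpha}=\E[\rho_a\mid a_i=\alpha]$. Apply Lemma \ref{lem:rigid} to each pencil $L\circ\iota_i$ and sum over $i$. This gives
\[ \sum_i\E_\alpha\|\rho_{i,\alpha}^{1/2}-\rho^{1/2}\|_F^2\ge\epsilon k . \]

Let $D(\rho'\|\rho)=\tr\rho'(\ln\rho'-\ln\rho)$ be the relative entropy. Expanding in the two eigenbases and using $\ln s\ge2(1-s^{-1/2})$ gives $D(\rho'\|\rho)\ge\|\rho'^{1/2}-\rho^{1/2}\|_F^2$. Moreover, $\E_\alpha D(\rho_{i,\alpha}\|\rho)$ is the mutual information between $a_i$ and the state $\rho_a$. The $a_i$ are independent, so by strong subadditivity these mutual informations sum to at most $\ln B$. This is the argument behind Nayak's bound on random access codes \cite{Na}. We conclude that $B\ge\exp(\epsilon k)$.

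\medskip\noindent\textbf{Hausdorff error.} Suppose $\hdist(K,K')\le\eta\le1/(48k)$, and put $\eta_1=48k\eta$. By \eqref{eq:fractions} we have $F\le2|y|^2/(t-|h|)$, so $K$ contains the ball of radius $1/4$ about $e$. Each point of that ball has norm at most $2k$, and so is within $1/8$ of $K'$. By convexity, $K'$ contains the ball of radius $1/8$ about $e$.

From $2|y|^2\le tF$ we get $|y|\le t+F$. Thus every $x\in K$ satisfies $|x|\le2z+3\sum_it_i\le6k\,\ell(x)$. Since $x$ is within $\eta|x|$ of $K'$, it follows that $x+\eta_1\ell(x)e\in K'$. That is, $K\subseteq(K')^{\eta_1}$.

Conversely, let $x'\in K'$, and choose $x\in K$ within $\eta|x'|$ of it. Then
\[ |x'|\le2|x|\le12k\,\ell(x)\le12k\big(\ell(x')+\eta|x'|\big), \]
so $|x'|\le24k\,\ell(x')$. As $x'+4\eta|x'|e\in K$, we obtain $K'\subseteq K^{2\eta_1}$. Altogether,
\[ K\subseteq(K')^{\eta_1}\subseteq K^{5\eta_1}. \]
A spectrahedral representation of $K'$ yields one of $(K')^{\eta_1}$ of the same dimension. So the first part applies as soon as $5\eta_1<\eta_0$.
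\end{proof}

\appendix
\section*{Appendix}

\begin{proof}[Proof of Lemma \ref{lem:rigid}]
Suppose the lemma is false, and enumerate $\A$. For each $j$, take a counterexample with $\epsilon=j^{-2}$ and with $\A_0$ consisting of the first $j$ points. Every term in the average is then less than $2/j$. For $\alpha,\alpha'\in\A_0$, define a linear functional on $\R^8$ by
\[ \Theta^j_{\alpha\alpha'}(w)=\tr\big(\rho_\alpha^{1/2}L(w)\rho_{\alpha'}^{1/2}\big). \]
The matrix $\Theta^j(w)$ is symmetric, and it is positive semidefinite for $w\in K_1$. As $j\to\infty$, we have $\Theta^j_{\alpha\alpha'}(e_z)\to1$ and $\Theta^j_{\alpha\alpha}(\alpha)\to0$.

The functionals $\Theta^j_{\alpha\alpha}$ are nonnegative on $K_1$ and bounded at the interior point $\alpha+e_z$, so they are bounded in $j$. By the Cauchy--Schwarz inequality on $K_1$, so are the $\Theta^j_{\alpha\alpha'}$. Along a diagonal subsequence we obtain a limit $\Theta$ indexed by $\A\times\A$, with
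\[ \Theta(w)\succeq0\quad(w\in K_1),\qquad \Theta_{\alpha\alpha'}(e_z)=1,\qquad \Theta_{\alpha\alpha}(\alpha)=0 . \]

View $\Theta(w)$ as a bilinear form on finitely supported functions $f:\A\to\R$, and write $\Theta(w)[f]$ for its quadratic form. By linearity,
\[ \Theta(z,t,h,y)[f]=z\Big(\sum_\alpha f(\alpha)\Big)^2+tT[f]+H(h)[f]+Y(y)[f], \]
where $H$ and $Y$ are linear. Let $\mathcal E$ be the space of functions with sum zero, and let $o$ be the indicator function of the point $(0,1,0,0)\in\A$.

The points $(0,1,\pm h,0)$ with $|h|\le1$ lie in $K_1$, so $T\pm H(h)\succeq0$. Since $T[o]=0$, the function $o$ is in the kernel of $T$ and of every $H(h)$. Next, $(2|y|^2,1,0,y)\in K_1$ for all $y$. For $f\in\mathcal E$ this gives $T[f]+Y(y)[f]\ge0$ for all $y$, so $Y(y)[f]=0$. At $o$ it gives $2|y|^2+Y(y)[o]\ge0$ for all $y$, so $Y(y)[o]=0$. Therefore, for $f\in\mathcal E$ and $|h|<1$,
\begin{equation}\label{eq:realize}
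0\le\Theta\big(F(1,h,y),1,h,y\big)[o+f]=F(1,h,y)+2Y(y)(o,f)+T[f]+H(h)[f].
\end{equation}
When $h$ and $y$ are rational, equality is attained by taking $o+f$ to be the indicator function of the corresponding point of $\A$.

Let $\mathcal H$ be the Hilbert space obtained from $\mathcal E$ and the semidefinite inner product $T$. The form $H(h)$ defines a self-adjoint operator on $\mathcal H$ of norm at most $|h|$. By \eqref{eq:realize} with $h=0$, the functional $Y(y)(o,\cdot)$ is bounded on $\mathcal H$. It is therefore represented by a vector $W(y)\in\mathcal H$ that depends linearly on $y$. Minimizing \eqref{eq:realize} over $f$ gives
\[ F(1,h,y)=\big\langle W(y),(\mathrm{Id}+H(h))^{-1}W(y)\big\rangle \]
at rational points, and by continuity for all $y$ and all $|h|<1$.

Comparing the terms of degree two in $h$ yields $c(h,y)=\|H(h)W(y)\|^2$. The vector $H(h)W(y)$ is bilinear in $h$ and $y$, so it ranges in a space of dimension at most nine. Thus $c$ is a sum of squares of bilinear forms, contradicting \cite{CL}.
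\end{proof}

\end{document}
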